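# The Stein–Strömberg bound for convex bodies is sharp up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stein and Strömberg proved that the centered maximal operator of any symmetric convex body in $\mathbb R^n$ has weak type $(1,1)$ constant $O(n\log n)$. The best previously known lower bound was of order $n^{1/4}$. We construct bodies whose constant is at least $cn/(\log n)^{5/2}$, so the optimal exponent of $n$ is $1$. For cubes we raise the lower bound to $c\sqrt n$. For dyadic radii we show that the worst constant has order exactly $\log n$.

## 1. Introduction

For an origin-symmetric convex body $K\subset\mathbb R^n$ and a nonempty set $\mathcal R\subset(0,\infty)$, let $W(K,\mathcal R)$ be the best constant in
$$
\lambda\,\Big|\Big\{x:\ \sup_{r\in\mathcal R}\frac1{|rK|}\int_{x+rK}|f|>\lambda\Big\}\Big|\le W(K,\mathcal R)\,\|f\|_1 .
$$
Write $W(K)=W(K,(0,\infty))$ and $Q_n=[-\frac12,\frac12]^n$.

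### Previous results

Melas [M] proved that $W(Q_1)=(11+\sqrt{61})/12$. In high dimensions the following was known; see [DGM] for a survey.

* Stein and Strömberg [SS] proved $W(K)\le Cn\log n$ for every $K$. Menárguez and Soria [MS2] proved $W(K,2^{\mathbb Z})\le C\log n$.
* Aldaz [Al] proved $W(Q_n)\to\infty$. Aubrun [Au] obtained $W(Q_n)\ge(\log n)^{1-o(1)}$, and Iakovlev and Strömberg [IS] obtained $W(Q_n)\ge cn^{1/4}$. To my knowledge this was the best lower bound for any sequence of symmetric convex bodies.
* Naor and Tao [NT] extended both upper bounds to Ahlfors–David regular metric measure spaces and showed that both are sharp in that class. Their examples are not normed spaces, so they leave open whether the geometry of a norm gives better bounds.
* For Euclidean balls better bounds do hold: $O(n)$ by [SS], and $O(\sqrt n\log n)$ by Spector and Stockdale [SpS]. See [LD] for further recent results on balls.

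### New results

A body is *unconditional* if it is invariant under sign changes of the coordinates. In the following statements $n\ge2$ and $c>0$ is an absolute constant.

**Theorem A.** *There is an unconditional convex body $K\subset\mathbb R^n$ with*
$$W(K)\ge W(K,[1,2])\ge \frac{c\,n}{(\log n)^{5/2}}.$$
*Consequently $\sup_K W(K)=n^{1+o(1)}$.*

**Theorem B.** $W(Q_n)\ge W(Q_n,[1,2])\ge c\sqrt n$.

**Theorem C.** *There is an unconditional convex body $K\subset\mathbb R^n$ with $W(K,2^{\mathbb Z})\ge c\log n$. Consequently $\sup_KW(K,2^{\mathbb Z})\asymp\log n$.*

Thus the Stein–Strömberg bound cannot be improved by any power of $n$, and the Menárguez–Soria bound is optimal. I do not determine the exact logarithmic factor in $\sup_KW(K)$, or the exponent for cubes.

### The method

Our construction resembles Melas's treatment of the line. Following de Guzmán [G] and Menárguez–Soria [MS1], he replaces functions by Dirac masses and views one level set as a union of pieces generated by groups of atoms. His near-extremal configurations [M, Appendix] are built by adding auxiliary atoms. These are tuned so that a larger radius reuses the old atoms, reaches the same level, and covers a region not yet covered.

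We carry out a similar tuning for up to $cn$ radii at once. Start with a lattice of atoms, as in [Al], and a range of radii over which the typical average *increases*. In additional coordinates, place atoms whose averages decrease at exactly the opposite rate and which force different radii to cover disjoint regions. If the logarithm of the lattice average fluctuates by $T$, each radius then contributes $c/T$ to the constant (Section 3).

For the cube $T\asymp\sqrt n$, which gives Theorem B. For Theorem A we construct a body with $T=O(\log^2n)$ (Sections 4 and 5).

Throughout, $c,C$ denote positive constants that are independent of $n$ and may change from line to line.

## 2. Periodic configurations

A torus means $\mathbb T=\mathbb R^n/\Lambda$ with $\Lambda=\prod_i\ell_i\mathbb Z$. Densities on a torus are always taken with respect to its Haar probability measure $\mathsf m$.

**Lemma 1.** *Let $U$ be uniform on $K$, let $Y$ be an independent random point of $\mathbb T$, and let $f_r$ be the density of $Y+rU$ on $\mathbb T$. For every nonempty finite $\mathcal F\subset\mathcal R$ and every $\lambda>0$,*
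$$\lambda\,\mathsf m\{\max_{r\in\mathcal F}f_r\ge\lambda\}\le W(K,\mathcal R).$$

*Proof.* For finitely many radii the weak type inequality extends to finite measures. To see this, mollify the measure, pass to a subsequence along which the averages converge almost everywhere, and apply Fatou's lemma.

Let $\nu$ be the periodic lift of the law of $Y$, and let $\omega$ be the volume of a cell of $\Lambda$. Then $f_r(x)=\omega\,\nu(x+rK)/|rK|$. Restrict $\nu$ to a box of $N^n$ cells. The restriction has mass $N^n$, and its averages at the radii in $\mathcal F$ equal $f_r/\omega$ on $(1-o(1))N^n$ cells. Apply the inequality at level $\lambda'/\omega$ with $\lambda'<\lambda$. Then let $N\to\infty$ and $\lambda'\uparrow\lambda$. ∎

Taking $Y$ uniform on $\mathbb T$ shows that $W(K,\mathcal R)\ge1$. We also have
$$W(K\times Q_d,\mathcal R)\ge W(K,\mathcal R).\tag{1}$$
Indeed, by monotone convergence it suffices to treat finite $\mathcal R$, and then one tests on $f\otimes\mathbf 1_{[-N,N]^d}$ with $N\to\infty$.

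## 3. Bringing many radii to the same level

**Proposition 2.** *Let $0<h_0\le\frac12$, and let $D\in C^2[0,h_0]$ satisfy $D'>0$ and $D''<0$ on $[0,h_0]$. There are $c,C>0$, depending only on $D$ and $h_0$, with the following property.*

*Let $U$ be uniform on a symmetric convex body $K\subset\mathbb R^n$, and let $f_\tau$ be the density of $e^\tau U$ on a torus $\mathbb R^n/\Lambda$. Suppose that $0<h\le h_0$, $T\ge1$, and*
$$\mathbb P\big(|\log f_\tau(e^\tau U)-nD(\tau)|\le T\big)\ge\tfrac9{10}\qquad(0\le\tau\le h).\tag{2}$$
*Then $W(K\times Q_d,[1,2])\ge c\,nh/T$ for every $d\ge Cn$.*

*Proof.* Since $W\ge1$, we may assume that $nh$ is larger than any given constant.

**Step 1: a polygonal approximation of $nD$.** Put
$$k_0=\lfloor nD'(h_0)\rfloor,\qquad k=\lceil\sqrt n\,\rceil,\qquad \psi=nD'-k_0,\qquad B=\lceil\psi(0)/k\rceil .$$
Then $k_0\ge cn$, $\;0\le\psi(h_0)<1$, and $cn\le-\psi'\le Cn$. For $1\le b\le B$ define
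$$\varphi_b=\min\{k,(\psi-(b-1)k)_+\},\qquad t_b=\frac1k\int_0^{h_0}\varphi_b .$$
Note that $\sum_b\varphi_b=\psi$.

The intervals $I_b=\{\tau\in[0,h_0]:(b-1)k\le\psi(\tau)\le bk\}$ are nonempty, have disjoint interiors, and have length at most $Ck/n$. The function $\varphi_b$ equals $k$ to the left of $I_b$ and $0$ to the right. Hence $t_b\in I_b$, and $\int_0^\tau\varphi_b=k\min(\tau,t_b)$ unless $\tau$ is interior to $I_b$. In that case the two sides differ by at most $k|I_b|\le C$. Summing over $b$ gives
$$\Big|k_0\tau+\sum_{b=1}^Bk\min(\tau,t_b)-n\big(D(\tau)-D(0)\big)\Big|\le C\qquad(0\le\tau\le h_0).\tag{3}$$
Moreover,
$$k|\tau-t_b|\ge \frac{k\,|\psi(\tau)-\psi(t_b)|}{Cn}\ge c\big(|\psi(\tau)/k-b|-1\big),$$
so
$$\sum_{b=1}^Be^{-k|\tau-t_b|/2}\le C.\tag{4}$$

**Step 2: the auxiliary atoms.** For each $b$, choose $N_b=\lceil(4e^{-t_b})^k\rceil$ independent uniform points, called atoms, in the torus $\mathbb T_b=(\mathbb R/4\mathbb Z)^k$. Let $Y_b$ be one of these atoms chosen uniformly at random, and let $U_b$ be uniform on $Q_k$. All choices are independent.

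The cube $e^\tau Q_k$ embeds in $\mathbb T_b$ and has Haar measure $\alpha=(e^\tau/4)^k$. Put $\rho=N_b\alpha$. Since $4e^{-t_b}\ge2$,
$$\log\rho=k(\tau-t_b)+O(2^{-k}).$$
Given the atoms, the density of $Y_b+e^\tau U_b$ at $x$ is $\rho^{-1}$ times the number of atoms in $x+e^\tau Q_k$. Let $G_b(\tau)$ be its value at the point $Y_b+e^\tau U_b$ itself. With respect to all the randomness,
$$G_b(\tau)=(1+Z)/\rho,\qquad Z\sim\mathrm{Bin}(N_b-1,\alpha).$$

If $\rho\le1$, then $\mathbb E\log(1+Z)\le\rho$. If $\rho\ge1$, we use
$$|\log x|\le\frac{|x-1|}{\sqrt x},\qquad \mathbb E(1+Z-\rho)^2\le2\rho,\qquad \mathbb E\frac1{1+Z}=\frac{1-(1-\alpha)^{N_b}}{\rho}\le\frac1\rho .$$
By Cauchy–Schwarz these give $\mathbb E|\log G_b(\tau)|\le\sqrt{2/\rho}$. In both cases,
$$\mathbb E\big|\log G_b(\tau)-k\big(t_b-\min(\tau,t_b)\big)\big|\le Ce^{-k|\tau-t_b|/2}+C2^{-k}.\tag{5}$$

Finally, take $\mathbb T_0=(\mathbb R/4\mathbb Z)^{k_0}$ with a single atom at $0$, and let $U_0$ be uniform on $Q_{k_0}$. The corresponding density value is $G_0(\tau)=(4e^{-\tau})^{k_0}$.

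By (3), (4), (5) and $B\le Ck$, there is a deterministic number $a$, independent of $\tau$, such that
$$\eta(\tau):=\sum_{b=0}^B\log G_b(\tau)+nD(\tau)-a\qquad\text{satisfies}\qquad\mathbb E|\eta(\tau)|\le C_1 .$$

Let $M=\lfloor hk_0\rfloor\ge cnh$ and $\tau_j=j/k_0$. Fix the atoms so that, with respect to the remaining randomness,
$$\frac1M\sum_{j=1}^M\mathbb E|\eta(\tau_j)|\le C_1.\tag{6}$$

**Step 3: disjoint pieces of one level set.** Let $d_0=k_0+Bk\le Cn$. The vector $(U,U_0,U_1,\dots,U_B)$ is uniform on $K\times Q_{d_0}$. On the product of all the tori, let $\Gamma_j$ be the density of
$$X_j=(0,0,Y_1,\dots,Y_B)+e^{\tau_j}(U,U_0,U_1,\dots,U_B).$$
By independence,
$$\log\Gamma_j(X_j)=a+\eta(\tau_j)+\big(\log f_{\tau_j}(e^{\tau_j}U)-nD(\tau_j)\big).$$

Let $E_j$ be the set of points whose $\mathbb T_0$-component lies in $e^{\tau_j}Q_{k_0}\setminus e^{\tau_{j-1}}Q_{k_0}$. These sets are pairwise disjoint, and $\mathbb P(X_j\in E_j)=1-e^{-1}>\frac35$. Put $T'=T+10C_1$. By (2), (6) and Markov's inequality,
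$$\sum_{j=1}^M\int_{E_j\cap\{|\log\Gamma_j-a|\le T'\}}\Gamma_j\,d\mathsf m\ \ge\ \Big(\frac35-\frac1{10}-\frac1{10}\Big)M .$$
Cover $[a-T',a+T']$ by at most $2T'+1$ intervals of the form $[s,s+1)$. For one of them,
$$\frac{cM}{T}\le\sum_{j=1}^M\int_{E_j\cap\{s\le\log\Gamma_j<s+1\}}\Gamma_j\,d\mathsf m\le e^{s+1}\,\mathsf m\{\max_j\Gamma_j\ge e^s\}.$$
By Lemma 1, the right side is at most $e\,W(K\times Q_{d_0},[1,2])$. Now apply (1). ∎

### Proof of Theorem B

Take $K=Q_n$, $\Lambda=\mathbb Z^n$ and $h=h_0=\frac14$. Let $r=e^\tau$. Each coordinate of $rU$ modulo $1$ has density $2/r$ on an arc of length $r-1$, and density $1/r$ elsewhere. Hence
$$\log f_\tau(e^\tau U)=Z\log2-n\tau,\qquad Z\sim\mathrm{Bin}\big(n,2(1-e^{-\tau})\big).$$
This has variance at most $n/4$ and mean $nD(\tau)$, where
$$D(\tau)=2(1-e^{-\tau})\log2-\tau .$$
On $[0,\frac14]$ we have $D''<0$ and $D'\ge2e^{-1/4}\log2-1>0$. Chebyshev's inequality gives (2) with $T=2\sqrt n$.

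Proposition 2 now gives $W(Q_{n+d},[1,2])\ge c\sqrt n$ for all $d\ge Cn$. This proves the theorem in all large dimensions, and $W\ge1$ covers the rest. ∎

## 4. A small-ball estimate

To reduce $T$, we will build into the body the requirement that about $\log n$ sums stay very close to their means. The next lemma bounds the cost of this requirement, with no nondegeneracy assumption. Its proof is a discrete version of the classical device of steering a process by a Brownian-bridge drift and estimating the relative entropy (Föllmer's method; see [L]).

**Lemma 3.** *Let $X_1,\dots,X_n$ be i.i.d. centered random vectors in $\mathbb R^J$ with Euclidean norm $|X_i|\le1$. Put $R=4J(2+\log n)$. Then*
$$\mathbb P\big(|X_1+\dots+X_n|\le R\big)\ge\tfrac14e^{-R}.$$

*Proof.* Let $\Sigma$ be the covariance matrix of $X_1$. For $0\le k\le n$ put
$$S_k=X_1+\dots+X_k,\qquad A_k=\big(RI+(n-k)\Sigma\big)^{-1},\qquad\Phi_k=\langle S_k,A_kS_k\rangle .$$
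Let $\sigma$ be the first $k$ with $\Phi_k>R$, and let $\sigma=n$ if there is none. Set $\theta_k=\mathbf 1_{\{k<\sigma\}}A_kS_k$. Since $A_k\le R^{-1}I$, we have $|\theta_k|^2\le\Phi_k/R\le1$ for $k<\sigma$. Therefore
$$\mathcal L=\prod_{k=0}^{n-1}\big(1-\langle\theta_k,X_{k+1}\rangle\big)$$
is nonnegative and has mean $1$. Define $d\widetilde{\mathbb P}=\mathcal L\,d\mathbb P$.

Under $\widetilde{\mathbb P}$, given the first $k$ steps, $X_{k+1}$ has density $1-\langle\theta_k,\cdot\rangle\le2$ relative to its original law, and its mean is $-\Sigma\theta_k$. Write $\widetilde{\mathbb E}_k$ for this conditional expectation.

The matrices involved commute, and $A_{k+1}-A_k=A_{k+1}\Sigma A_k\ge A_k\Sigma A_k$. Thus on $\{k<\sigma\}$,
$$
\begin{aligned}
\widetilde{\mathbb E}_k\Phi_{k+1}&\le\langle S_k,A_{k+1}S_k\rangle-2\langle S_k,A_{k+1}\Sigma A_kS_k\rangle+2\operatorname{tr}(A_{k+1}\Sigma)\\
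&\le\Phi_k-\langle\theta_k,\Sigma\theta_k\rangle+2\operatorname{tr}(A_{k+1}\Sigma).
\end{aligned}
$$
Also, since $\log(1-x)\le-x$,
$$\widetilde{\mathbb E}_k\log\big(1-\langle\theta_k,X_{k+1}\rangle\big)\le\langle\theta_k,\Sigma\theta_k\rangle .$$
Adding these inequalities and summing over $k<\sigma$ gives
$$\widetilde{\mathbb E}\,\Phi_\sigma+\widetilde{\mathbb E}\log\mathcal L\le2\sum_{k=1}^n\operatorname{tr}(A_k\Sigma)\le2J\Big(\frac1R+\sum_{j=1}^{n-1}\frac1j\Big)\le\frac R2 .$$

Both terms on the left are nonnegative, the second being a relative entropy. Hence the event $G=\{\Phi_\sigma\le R\}$ has $\widetilde{\mathbb P}(G)\ge\frac12$. On $G$ we have $\sigma=n$ and $|S_n|^2=R\Phi_n\le R^2$.

Finally, Jensen's inequality on $G$ and on its complement gives
$$\widetilde{\mathbb P}(G)\log\frac1{\mathbb P(G)}\le\widetilde{\mathbb E}\log\mathcal L+\log2\le\frac R2+\log2 .$$
So $\mathbb P(G)\ge\frac14e^{-R}$. ∎

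## 5. Proof of Theorem A

### 5.1. A one-dimensional density

We first need an analytic, uniformly log-concave density whose periodization becomes less uniform over some range of dilations.

Let $L\ge1$ be a large absolute constant, put $\varepsilon=1/(4L^2)$, and define
$$p(u)=e^{-v(u)}=\frac{e^{-u^2/2}\,(1+\varepsilon\cos Lu)}{\sqrt{2\pi}\,(1+\varepsilon e^{-L^2/2})}.$$
This is an even probability density. It satisfies $v\ge0$ and $v''\ge1-\varepsilon L^2/(1-\varepsilon)\ge\frac12$. Its characteristic function is
$$\hat p(\omega)=\frac{e^{-\omega^2/2}+\frac\varepsilon2\big(e^{-(\omega-L)^2/2}+e^{-(\omega+L)^2/2}\big)}{1+\varepsilon e^{-L^2/2}} .$$

Let $\xi$ have density $p$. The density of $r\xi$ on $\mathbb R/2\pi\mathbb Z$ is the strictly positive function
$$q(r,x)=1+2\sum_{j\ge1}\hat p(jr)\cos jx .$$
The series defines a holomorphic function on $\{\operatorname{Re}(r^2)>0\}\times\mathbb C$.

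Let $H(r)=\int q(r,\cdot)\log q(r,\cdot)\,d\mathsf m$, a smooth function of $r>0$. Pinsker's inequality and $\log q\le q-1$ give
$$\tfrac12\hat p(r)^2\le H(r)\le2\sum_{j\ge1}\hat p(jr)^2 .$$
Thus $H(L)\ge\varepsilon^2/32=1/(512L^4)$, and $H(r)\to0$ as $r\to\infty$. Since $|2j/3-1|\ge j/6$ for all integers $j\ge1$, we also have $H(2L/3)\le Ce^{-L^2/36}$ with $C$ independent of $L$. Fix $L$ so large that $H(2L/3)<H(L)$.

The derivative of $t\mapsto H(e^t)$ is then positive at some point and negative at a later point. Apply the mean value theorem to this derivative between the first point and its next zero. This gives a point $\log r_0$ at which the first derivative is positive and the second is negative. Hence, for some $h_0\in(0,\frac12]$, the function
$$D(\tau)=H(r_0e^\tau)$$
satisfies $D'>0$ and $D''<0$ on $[0,h_0]$.

Define
$$g_\tau(u)=\log q(r_0e^\tau,r_0e^\tau u).$$
It has the following properties, with absolute constants $C,\delta>0$.

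1. For $0\le\tau\le h_0$, the function $g_\tau$ is even and $\mathbb E g_\tau(\xi)=D(\tau)$.
2. For $0\le\tau\le h_0$ and $u\in\mathbb R$, we have $|g_\tau(u)|+|\partial_u^2g_\tau(u)|\le C$.
3. For real $u$, the map $\tau\mapsto g_\tau(u)$ is holomorphic and bounded by $C$ on the complex disc $|\tau|\le\delta/(1+|u|)$.

Property 1 follows from the definitions. Property 2 holds because $\log q$ is smooth and periodic in $x$. For property 3, periodicity and compactness show that $\operatorname{Re}q\ge c$ and $|q|\le C$ when $r$ is in a small complex neighborhood of $r_0$ and $|\operatorname{Im}x|$ is small. On the stated disc, $|\operatorname{Im}(r_0e^\tau u)|\le2r_0\delta$, so a small $\delta$ suffices.

### 5.2. Controlling all radii at once

Let $n$ be large. Put
$$A=\sqrt{2\log n},\qquad h=\frac{\delta}{4(1+A)}\le h_0,$$
and define, for $u\in\mathbb R^n$,
$$V(u)=\sum_{i=1}^nv(u_i),\qquad\Delta(u)=\sup_{0\le\tau\le h}\Big|\sum_{i=1}^ng_\tau(u_i)-nD(\tau)\Big| .$$
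Let $P$ be the product probability measure $e^{-V(u)}du$.

**Lemma 4.** *With $T_0=C\log^2n$, we have $P(\Delta\le T_0)\ge e^{-T_0}$.*

*Proof.* For $|u|\le A$, property 3 and Cauchy's estimates on the circle $|\tau|=4h$ give
$$g_\tau(u)=\sum_{j\ge0}b_j(u)\Big(\frac\tau{2h}\Big)^j,\qquad b_j(u)\in\mathbb R,\quad|b_j(u)|\le C2^{-j}.$$
Let $J=\lceil\log n\rceil$. Define $b:\mathbb R\to\mathbb R^{J+1}$ by
$$b(u)=\begin{cases}(b_0(u),\dots,b_{J-1}(u),0),&|u|\le A,\\ (0,\dots,0,1),&|u|>A.\end{cases}$$
Then $|b(u)|\le C$.

For $0\le\tau\le h$, the vector $z_\tau=\big(1,\frac\tau{2h},\dots,(\frac\tau{2h})^{J-1},0\big)$ has norm at most $2$. The tail of the series is at most $C4^{-J}$, so with property 2 we get
$$|g_\tau(u)-\langle b(u),z_\tau\rangle|\le\frac Cn+C\,\mathbf 1_{\{|u|>A\}}.\tag{7}$$

Put $S=\sum_{i=1}^n\big(b(u_i)-\mathbb E b(\xi)\big)$. Since $\mathbb P(|\xi|>A)\le C/n$, the last coordinate of $S$ shows that $\#\{i:|u_i|>A\}\le|S|+C$. Apply (7) to each $u_i$ and, in expectation, to $\xi$. By property 1 this gives
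$$\Delta(u)\le C(1+|S|).$$
Now apply Lemma 3 to the summands of $S$, divided by a suitable constant. ∎

### 5.3. The body

By property 2 there is an absolute $\beta\in(0,1]$ with $\beta|\partial_u^2g_\tau|\le\frac12$ for $0\le\tau\le h_0$. The function $V+\beta\Delta$ is then **convex**, because it is the supremum, over $\tau\in[0,h]$ and both signs, of the convex functions
$$\sum_{i=1}^n(v\pm\beta g_\tau)(u_i)\mp\beta nD(\tau).$$
It is also even in each coordinate and tends to infinity with $|u|$.

Since $\int e^{-v/2}<\infty$, the exponential Markov inequality gives $P(V>Cn)\le e^{-n}$ for a suitable $C$. Recall that $V\ge0$. By Lemma 4 and the pigeonhole principle, there is an $s$ such that the set
$$\Omega=\{\Delta\le T_0,\ s\le V\le s+1\}$$
has $P(\Omega)\ge e^{-T_0}/(Cn)\ge e^{-2T_0}$. Hence $|\Omega|\ge e^{s-2T_0}$. Define
$$K=\{u\in\mathbb R^n:\ V(u)+\beta\Delta(u)\le s+1+T_0\}.$$
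This is an unconditional convex body containing $\Omega$. Its uniform probability measure $P_K$ satisfies
$$\frac{dP_K}{dP}=\frac{e^{V}\mathbf 1_K}{|K|}\le e^{1+3T_0-\beta\Delta}\le e^{4T_0-\beta\Delta}.\tag{8}$$

We now verify (2) for the lattice $\Lambda=(2\pi/r_0)\mathbb Z^n$. Fix $\tau\in[0,h]$. Let $f_\tau$ and $F_\tau$ be the densities of $e^\tau u$ modulo $\Lambda$ when $u$ has law $P_K$ and $P$, respectively. Then $F_\tau(x)=\prod_iq(r_0e^\tau,r_0x_i)$, so
$$|\log F_\tau(e^\tau u)-nD(\tau)|\le\Delta(u).$$
Let $U$ have law $P_K$. We have three estimates.

* By (8), $\mathbb P\big(\beta\Delta(U)>4T_0+4\big)\le e^{-4}$.
* By (8), $f_\tau\le e^{4T_0}F_\tau$ almost everywhere.
* The probability that $f_\tau(e^\tau U)<e^{-4}F_\tau(e^\tau U)$ equals $\int_{\{f_\tau<e^{-4}F_\tau\}}f_\tau\,d\mathsf m\le e^{-4}$.

Therefore, with probability at least $1-2e^{-4}>\frac9{10}$,
$$|\log f_\tau(e^\tau U)-nD(\tau)|\le C\log^2n .$$
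This is (2) with $T=C\log^2n$ and $h\asymp(\log n)^{-1/2}$. Proposition 2 gives
$$W(K\times Q_d,[1,2])\ge\frac{c\,n}{(\log n)^{5/2}}\qquad\text{for all }d\ge Cn .$$

The body $K\times Q_d$ is unconditional. Given a large dimension $N$, take $n=\lfloor N/(1+C)\rfloor$ and $d=N-n$. Small dimensions are covered by $W\ge1$. The last assertion of Theorem A follows from the bound $W(K)\le Cn\log n$ of [SS]. ∎

## 6. Proof of Theorem C

For dyadic radii it is enough to control a single sum. Let $n$ be large, and put
$$J=\Big\lfloor\frac{\log_2n}{16}\Big\rfloor,\qquad L=4^J\le n^{1/8}.$$
On $\mathbb T=(\mathbb R/2\pi\mathbb Z)^n$ define
$$F(x)=\sqrt{2/n}\,\sum_{i=1}^n\cos x_i,\qquad w(x)=e^{-J|F(x)|}.$$

**The body.** The function
$$V(u)=\tfrac12|u|^2+J|F(Lu)|$$
is convex on $\mathbb R^n$. Indeed, it is the maximum of two functions whose Hessians are at least $(1-JL^2\sqrt{2/n})I\ge0$. Put $t=n^4$ and
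$$K=\{(u,z)\in\mathbb R^n\times\mathbb R^{2t}:\ V(u)+|z|^2\le t\}.$$
This is an unconditional convex body.

The $u$-marginal $\kappa$ of the uniform distribution on $K$ is proportional to $(1-V/t)_+^t$, which is at most $e^{-V}$. On the box $|u|_\infty\le\sqrt n$ we have $V\le n^2=\sqrt t$, and so $(1-V/t)^t\ge e^{-V-1}$ there. With $\gamma_n$ the standard Gaussian density, it follows that
$$\kappa(u)\ge\frac{\gamma_n(u)\,w(Lu)\,\mathbf 1_{\{|u|_\infty\le\sqrt n\}}}{e\int\gamma_n(y)\,w(Ly)\,dy}.\tag{9}$$

**Periodization.** For $r\ge2^J\ge n^{1/16}/2$, Poisson summation gives, uniformly in $x\in\mathbb R$,
$$\frac{2\pi}r\sum_{l\in\mathbb Z}\gamma_1\Big(\frac{x+2\pi l}r\Big)=1+O(e^{-r^2/2}).$$
Deleting the terms with $|x+2\pi l|>r\sqrt n$ changes this by $O(e^{-n/2})$. Hence a product of $n$ such expressions, truncated or not, lies in $[\frac12,2]$. Taking $r=L$ shows that the integral in (9) is at most $2\int w\,d\mathsf m$.

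Now consider the dyadic radii $r_j=2^{-j}L\ge2^J$ for $1\le j\le J$. In Lemma 1, use the torus $\mathbb T\times(\mathbb R/\mathbb Z)^{2t}$, and let $Y$ be $0$ in the first factor and uniform in the second. Then $f_{r_j}$ depends only on $x\in\mathbb T$, and it is the periodization of the $r_j$-dilate of $\kappa$. Since $w(Lx/r_j)=w(2^jx)$ is $2\pi\mathbb Z^n$-periodic, (9) gives
$$f_{r_j}(x)\ge\frac{w(2^jx)}{4e\int w\,d\mathsf m}.\tag{10}$$

**The level set.** We use the Berry–Esseen theorem in the plane [Be]. It states that, for i.i.d. centered vectors $X_i\in\mathbb R^2$ with identity covariance, the probability that $n^{-1/2}\sum_i X_i$ lies in a given convex set differs from the standard Gaussian probability by at most $C\,\mathbb E|X_1|^3/\sqrt n$.

Apply it under $\mathsf m$ to the vectors $\sqrt2(\cos2^jx_i,\cos2^lx_i)$ with $j\ne l$. The sets $G_j=\{x:|F(2^jx)|\le1/J\}$ then satisfy
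$$\frac cJ\le\mathsf m(G_j)\le\frac CJ,\qquad\mathsf m(G_j\cap G_l)\le\frac C{J^2}\quad(j\ne l).$$
Likewise,
$$\int w\,d\mathsf m=\int_0^\infty e^{-s}\,\mathsf m\{|F|\le s/J\}\,ds\le\frac CJ .$$
By Cauchy–Schwarz,
$$\mathsf m\Big(\bigcup_{j=1}^JG_j\Big)\ge\frac{\big(\sum_j\mathsf m(G_j)\big)^2}{\sum_{j,l}\mathsf m(G_j\cap G_l)}\ge c .$$
By (10), $\max_jf_{r_j}\ge cJ$ on this union. Lemma 1 gives $W(K,2^{\mathbb Z})\ge cJ\ge c\log n$.

The dimension of $K$ is $n+2n^4$, so (1) and $W\ge1$ give the lower bound in every dimension. The matching upper bound is due to [MS2]; see also [NT, Corollary 1.2]. ∎
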